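# Sharp Alexandrov–Fenchel inequalities without symmetry or star-shapedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sheng and Wang proved the sharp Alexandrov–Fenchel inequalities for axiconvex hypersurfaces of revolution. We remove the symmetry in two ways. First, we prove the sharp inequality between area and total $k$-th mean curvature for every closed embedded $(k+1)$-convex hypersurface of $\mathbb R^{n+1}$. In this class the whole chain up to order $k$ holds if $k\le2$ or $n\ge 2k^3\log k$. Second, we prove a Bonnesen-type strengthening of the whole chain, in every dimension, for hypersurfaces swept out by round spheres with moving centres and tilting hyperplanes. This contains the theorem of Sheng and Wang.

## 1. Introduction

Let $\Sigma=\partial\Omega\subset\mathbb R^{n+1}$, $n\ge2$, be a closed connected embedded hypersurface, with outward normal $\nu$ and shape operator $A=d\nu$. Put
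$$H_j=\binom nj^{-1}\sigma_j(A),\qquad \mathcal M_j=\frac1{|\mathbb S^n|}\int_\Sigma H_j\,dA .$$
We call $\Sigma$ *$k$-convex* if $H_1,\dots,H_k\ge0$. For convex $\Sigma$, the Alexandrov–Fenchel inequalities state that
$$\mathcal M_\ell^{1/(n-\ell)}\le \mathcal M_k^{1/(n-k)},\qquad 0\le \ell<k\le n-1. \tag{AF$_{\ell,k}$}$$

### Previous results for nonconvex hypersurfaces

* Sheng and Wang [SW] proved all of (AF$_{\ell,k}$) for axiconvex $C^{1,1}$ hypersurfaces of revolution, extending [DHMT] and [LWZ].
* Guan and Li [GL] proved (AF$_{\ell,k}$) for star-shaped $k$-convex hypersurfaces. Li [L] extended this to spiral-star-shaped ones.
* For arbitrary $(k+1)$-convex hypersurfaces, Chang and Wang [CW1] proved (AF$_{\ell,k}$) with a non-sharp constant. In this class the sharp constant was known for the comparison of $\mathcal M_k$ with the enclosed volume, by Chang–Wang [CW2] and Qiu [Q].
* (AF$_{0,1}$) holds for outward-minimizing boundaries, by work of Huisken; see [FS, AFM]. For $n=2$ it was recently proved for all mean-convex surfaces by Li–Li [LL2], Fogagnolo–Mazzieri [FM] and Luo–Wei [LW]. The mean-convex case is open for $n\ge3$ [FM].
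* Li and Li [LL1] also obtained (AF$_{n-2,n-1}$) for $(n-1)$-convex hypersurfaces diffeomorphic to $\mathbb S^n$.

### New results

**Theorem 1.** *Let $\Sigma$ be smooth and $(k+1)$-convex, and let $0\le\ell<k\le n-1$. Then (AF$_{\ell,k}$) holds, with equality only for round spheres, in each of the following cases:*

* *(a) $\ell=0$, with $k$ and $n$ arbitrary;*
* *(b) $k\le2$, with $\ell$ and $n$ arbitrary;*
* *(c) $n\ge 2k^3\log k$, with $\ell$ arbitrary.*

Thus, for each $k$, the Chang–Wang inequalities hold with the sharp constant in all but finitely many dimensions. Case (a) and the isoperimetric inequality imply the volume inequalities of [CW2, Q].

Smooth closed embedded hypersurfaces with $H_2\ge0$ have $H_1\ge0$ [HW]. Hence Minkowski's inequality (AF$_{0,1}$) holds for every such hypersurface of nonnegative scalar curvature, in every dimension.

There is no global hypothesis in Theorem 1. For example, it applies to thin tubes around closed connected submanifolds of codimension at least $k+2$, which need not be topological spheres or outward-minimizing. We do not settle the conjectured case of merely $k$-convex hypersurfaces. For $\ell\ge1$ and each $k\ge3$, finitely many dimensions also remain open.

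The second theorem has no curvature hypothesis. Let $c:[0,L]\to\mathbb R^{n+1}$, $\rho:[0,L]\to\mathbb R$ and $O:[0,L]\to SO(n+1)$ be $C^{1,1}$, with $\rho(0)=\rho(L)=0$ and $\rho>0$ on $(0,L)$. For $\omega\in\mathbb S^{n-1}$ put
$$\varpi=O(t)(\omega,0),\qquad N=O(t)(0,1),\qquad X(t,\omega)=c(t)+\rho(t)\varpi .$$
Assume that
$$(\partial_tX\cdot\varpi,\ \partial_tX\cdot N)=v(\cos\theta,\sin\theta)\qquad\text{with } v>0,\quad 0\le\theta\le\pi .$$
We call a $C^{1,1}$ hypersurface $\Sigma$ *sphere-swept* if such an $X$ parametrizes it, injectively except at the two poles, with outward normal $\nu=\sin\theta\,\varpi-\cos\theta\,N$. The axiconvex hypersurfaces of [SW] are the special case in which $O=I$ and $c$ moves along the last coordinate axis.

For $R>0$ define
$$\delta_j(R)=\frac{\mathcal M_jR^{j-n}-1}{n-j}.$$

**Theorem 2.** *If $\Sigma$ is sphere-swept and $R=\max\rho$, then $\mathcal M_0,\dots,\mathcal M_{n-1}$ are positive and*
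$$\delta_0(R)\le\delta_1(R)\le\dots\le\delta_{n-1}(R).$$
*Consequently all of (AF$_{\ell,k}$) hold, with equality only for round spheres.*

This contains [SW, Theorem 1.2]. By the folding lemma of [SW], it also strengthens their sign-corrected inequalities. For convex bodies of revolution, linear inequalities involving the equatorial radius go back to Hadwiger [Ha].

Both theorems use the following consequence of the inequality $x^a\le1+a(x-1)$, with $a=\frac{n-k}{n-\ell}$ and $x=\mathcal M_\ell R^{\ell-n}$.

**(∗)** If $\mathcal M_\ell\ge0$ and $\delta_\ell(R)\le\delta_k(R)$ for some $R>0$, then (AF$_{\ell,k}$) holds. Equality in (AF$_{\ell,k}$) then forces $\delta_\ell(R)=\delta_k(R)=0$.

### Method

We rotate $\nu$ to another unit field $\xi$ and compute the change in the curvature integrals exactly. For Theorem 1, $\xi$ is built from the restriction of a convex function to $\Sigma$, as in [CW2, Q]; compare also [B]. That function is not an optimal transport potential. It is the largest subsolution of a differential inequality, and its level sets play the role of circumscribed spheres.

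## 2. Rotating the normal

On $\mathbb R^{n+1}\times\mathbb S^n$ let $F_t(x,\xi)=x+t\xi$. The classical Lipschitz–Killing $n$-forms $\Theta_j$ are defined by
$$\sum_jt^j\,\Theta_j(v_1,\dots,v_n)=\det(\xi,dF_tv_1,\dots,dF_tv_n).$$
By Cartan's formula, $\sum_j t^jd\Theta_j=\partial_t(F_t^*\mathrm{vol})$. For a unit field $\xi$ along $\Sigma$, write $\xi^*\Theta_j$ for the pullback by $x\mapsto(x,\xi(x))$. Then $\nu^*\Theta_j=\sigma_j(A)\,dA$.

Let $\phi\ge0$ be a function on $\Sigma$, and let $e$ be a unit tangent field defined where $\phi>0$. Set $\xi_\alpha=\cos\alpha\,\nu+\sin\alpha\,e$. In a positive orthonormal frame with $e_1=e$, let
$$S_\alpha=(\partial_{e_a}\xi_\alpha\cdot e_b)_{a,b\ge2}.$$
Expanding in the frame $(\xi_\alpha,\partial_\alpha\xi_\alpha,e_2,\dots,e_n)$ gives
$$\det\big(t\,\partial_\alpha\xi_\alpha,\ e_1+t\partial_{e_1}\xi_\alpha,\dots,e_n+t\partial_{e_n}\xi_\alpha\big)=-t\sin\alpha\,\det(I+tS_\alpha).$$
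So, whenever the homotopy $\xi_{\sigma\phi}$, $0\le\sigma\le1$, is Lipschitz, Stokes' theorem yields
$$\int_\Sigma\sigma_j(A)\,dA=\int_\Sigma\xi_\phi^*\Theta_j+(j+1)\int_\Sigma\int_0^\phi\sin\alpha\;\sigma_j(S_\alpha)\,d\alpha\,dA. \tag{2.1}$$

## 3. Proof of Theorem 2

Scale so that $R=1$. We have $dA=v\rho^{n-1}dt\,d\omega$. The averages over $\omega$ of $v\cos\theta$ and $v\sin\theta$ are $\rho'$ and $c'\cdot N$, respectively.

Apply (2.1) on $[0,L]\times\mathbb S^{n-1}$, with $e=-\cos\theta\,\varpi-\sin\theta\,N$ and $\phi=\theta$. For $j\le n-1$ there are no boundary terms, since $X$ is constant on each end. Here
$$\xi_\alpha=\sin(\theta-\alpha)\varpi-\cos(\theta-\alpha)N,\qquad S_\alpha=\rho^{-1}\sin(\theta-\alpha)I,\qquad \xi_\theta=-N(t).$$
The form $\xi_\theta^*\Theta_j$ vanishes for $j\ge2$. It equals $\pm\rho^{n-1}N'\cdot\varpi\,dt\,d\omega$ for $j=1$, and $\cos\theta\,dA$ for $j=0$. In each case its integral is zero. Hence
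$$\frac{n|\mathbb S^n|}{n-j}\mathcal M_j=(j+1)\int_\Sigma\rho^{-j}\int_0^\theta\sin(\theta-\alpha)\sin^j\alpha\,d\alpha\,dA>0. \tag{3.1}$$

Choose $t_0$ with $\rho(t_0)=1$. Define $\psi(t)\in[0,\pi]$ by $\sin\psi=\rho$, with $\psi\le\pi/2$ for $t\le t_0$ and $\psi\ge\pi/2$ for $t\ge t_0$. Split the inner integral in (3.1) at $\psi$. With $K(\psi)=\int_0^\psi\sin^{j+1}$, the part $\int_0^\psi$ contributes
$$\int_\Sigma\rho\sin\theta\,dA-(j+1)|\mathbb S^{n-1}|\int_0^L\rho^{n-j-1}\rho'K(\psi)\,dt .$$
On each side of $t_0$, $\psi$ is a continuous function of $\rho$. We may therefore substitute and integrate by parts. The second term, including its sign, becomes
$$\frac{j+1}{n-j}|\mathbb S^{n-1}|\int_0^\pi\sin^{n+1}=\frac{j+1}{n-j}\cdot\frac n{n+1}|\mathbb S^n|.$$
Writing $u=\sin\alpha/\sin\psi$, we obtain
$$n|\mathbb S^n|\,\delta_j=\int_\Sigma\rho\sin\theta\,dA-\frac{n|\mathbb S^n|}{n+1}+\int_\Sigma E_j\,dA,\qquad E_j=(j+1)\int_\psi^\theta\sin(\theta-\alpha)u^j\,d\alpha. \tag{3.2}$$

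We claim that $E_j>E_{j-1}$ if $j\ge1$, $0<\psi<\pi$ and $\theta\ne\psi$. By symmetry assume $\psi\le\pi/2$. Both functions vanish at $\theta=\psi$. With $g(u)=u^j-u^{j-1}$, the reduction formula for $\int\sin^{j+1}$ gives
$$\partial_\theta(E_j-E_{j-1})=\frac{\sin\theta}{\sin\psi}\int_\psi^\theta g'(u)\,d\alpha .$$
There is $\alpha_0\in[0,\psi)$ such that $g'(u)<0$ on $(0,\alpha_0)$ and $g'(u)>0$ on $(\alpha_0,\psi]$. So for $0\le\theta<\psi$,
$$\cos\alpha_0\int_\theta^\psi g'(u)\,d\alpha>\int_\theta^\psi g'(u)\cos\alpha\,d\alpha=-\sin\psi\;g(u(\theta))\ge0 .$$
On $[\psi,\pi-\psi]$ we have $u\ge1$, so $g'(u)>0$. An integral from $\pi-\psi$ to $\theta>\pi-\psi$ is positive by the last display and the substitution $\alpha\mapsto\pi-\alpha$. Thus $\int_\psi^\theta g'(u)\,d\alpha$ has the sign of $\theta-\psi$, which proves the claim. The inequalities now follow from (3.2) and (∗).

Suppose equality holds in some (AF$_{\ell,k}$). Then $\delta_\ell=\delta_k=0$, so $\theta=\psi$. Hence $b:=X-\nu=c+\cos\psi\,N$ is a Lipschitz function of $t$ alone. Since $b'\cdot\nu=0$ for every $\omega$, we have $b'=\mu N$ with $\mu\cos\psi=0$. Also $c'\cdot N=\mu+\psi'\sin\psi$.

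Almost everywhere on $\{\psi=\pi/2\}$ we have $\psi'=0$, so $\mu=c'\cdot N\ge0$ there. Now (3.2) reads $0=|\mathbb S^{n-1}|\int\rho^n\mu\,dt$. Thus $b$ is constant and $\Sigma$ is a sphere. ∎

## 4. Two algebraic lemmas

The rest of the paper proves Theorem 1 and does not use the notation of Section 3.

We identify vectors with diagonal matrices, and $H_j$ is normalized by $H_j(I)=1$ in every dimension. Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We use Newton's inequalities and the following standard facts [G, CNS].

* $\Gamma_k$ is a convex cone of symmetric matrices. It is a component of $\{\sigma_k>0\}$, is stable under adding nonnegative matrices, and has closure $\{\sigma_1,\dots,\sigma_k\ge0\}$.
* Restriction to a hyperplane maps $\Gamma_k$ into $\Gamma_{k-1}$.
* If $X,Y\in\overline\Gamma_k$ and $j\le k$, then $t\mapsto\sigma_j(X+tY)$ has nonnegative coefficients.

**Lemma 3.** *Let $G$ be a polynomial of degree greater than $i\ge0$, all of whose roots are positive. Then every root of $G^{(i)}$ is at least $(i+1)|G(0)/G'(0)|$.*

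*Proof.* We may assume $G(x)=\prod(1-r_jx)$, with the $r_j>0$ distinct by continuity. Then $(-x)^iG^{(i)}(x)/i!=E(xr)$, where
$$E(y)=\sum_{|J|=i}\ \prod_{j\in J}y_j\prod_{j\notin J}(1-y_j).$$
Following Hoeffding [Ho], minimize $E$ on the simplex $\{y\ge0,\ \sum y_j=S\}$, where $0<S\le i+1$. Choose a minimizer with the fewest nonzero entries.

For fixed $y_1+y_2$ and fixed other entries, $E$ is affine in $y_1y_2$. If $y_1,y_2$ were nonzero and unequal, this affine function would be constant, and we could create another zero entry. So the minimizer has $L$ nonzero entries, all equal to $S/L$. The minimum is $0$ if $L<i$, and otherwise it is $\binom Li(S/L)^i(1-S/L)^{L-i}\ge0$.

Thus $G^{(i)}$ does not change sign on $(0,(i+1)/\sum r_j)$. Its roots are positive and simple, so none lies in that interval. ∎

Given a unit vector $e$, a prime on a matrix denotes its restriction to $e^\perp$.

**Lemma 4.** *Let $P\ge0$ and $A\in\overline\Gamma_{k+1}$ be $n\times n$ matrices. Let $b\ge0$ satisfy $P'\oplus(-b)\in\overline\Gamma_k$. Put $F=\sigma_k-b\sigma_{k-1}$ and write $F(P'+tA')=\sum x_it^i$. Then*
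$$F(P+cA)\ge x_0+\tfrac c2x_1\qquad\text{for all }c\ge0.$$

*Proof.* By continuity assume $P>0$ and $A\in\Gamma_{k+1}$. Put $X=P\oplus(-b)$ and $Y=A\oplus0$. Then $F(P+cA)=\sigma_k(X+cY)$ and $\sum x_it^i=\sigma_k(X'+tY')$. Let $a=\sigma_{k+1}(Y')/\sigma_k(Y')$.

*Step 1: $x_1\ge2a\,\sigma_{k-1}(X')$.* This is clear if $a\le0$, so let $a>0$. Put
$$G_j(t)=\sum_{i=0}^j\sigma_{j-i}(Y')\frac{(-t)^i}{i!},\qquad\text{so that }\ \frac{d}{dt}G_j=-G_{j-1}.$$
The polynomial $G_{k+1}$ is obtained from $(-t)^{k+1}/(k+1)!$ by applying $1-\lambda\,d/dt$ for each eigenvalue $\lambda$ of $Y'$. These operators preserve real-rootedness (Hermite–Poulain). The coefficients of $G_{k+1}$ alternate strictly, so its roots are positive.

By Lemma 3 and Rolle's theorem, $G_1,\dots,G_k$ are positive on $[0,2a)$. Moreover $\sigma_j(Y'\oplus(-t/L)I_L)\to G_j(t)$ as $L\to\infty$. So this matrix lies in $\Gamma_k$ for $0\le t<2a$ and large $L$. The derivative of $\sigma_k$ at $X'\oplus0$ in its direction is $x_1-t\sigma_{k-1}(X')$, which is therefore nonnegative. Let $t\to2a$.

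*Step 2.* For a symmetric matrix $Z$, let $\zeta_Z$ be the component of $Ze$ in $e^\perp$. For any $w>0$, expansion of the principal minors gives
$$\sigma_j(Z)=\sigma_j(Z')+(Z_{ee}-w)\sigma_{j-1}(Z')+w\,\sigma_{j-1}\big(Z'-\zeta_Z\zeta_Z^T/w\big). \tag{4.1}$$
Put $w_Y=Y_{ee}+a$. The same expansion gives
$$0<\sigma_{k+1}(Y)=w_Y\sigma_k(Y')-D\sigma_k(Y')[\zeta_Y\zeta_Y^T].$$
Hence $w_Y>0$. As $\sigma_k$ is affine in rank-one directions, it is positive on the segment from $Y'$ to $Y'-\zeta_Y\zeta_Y^T/w_Y$. So the latter matrix lies in $\Gamma_k$.

Let $p_1\le\dots\le p_{n-1}$ be the eigenvalues of $P'$. The Schur complement $P'-\zeta_P\zeta_P^T/P_{ee}$ is nonnegative. By interlacing, its eigenvalues dominate $(0,p_1,\dots,p_{n-2})$. Since $(p_1,\dots,p_{n-2},-b)\in\overline\Gamma_{k-1}$, we get $X'-\zeta_X\zeta_X^T/P_{ee}\in\overline\Gamma_{k-1}$.

Now take $Z=X+cY$ and $w=P_{ee}+cw_Y=Z_{ee}+ca$. By Cauchy–Schwarz,
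$$\zeta_Z\zeta_Z^T/w\le\zeta_X\zeta_X^T/P_{ee}+c\,\zeta_Y\zeta_Y^T/w_Y .$$
So $Z'-\zeta_Z\zeta_Z^T/w\in\overline\Gamma_{k-1}$, and (4.1) gives
$$\sigma_k(Z)\ge\sigma_k(Z')-ca\,\sigma_{k-1}(Z')=\sigma_k\big((0\oplus X')+c\,((-a)\oplus Y')\big).$$
By Newton's inequalities, $(-a)\oplus Y'\in\overline\Gamma_k$. So the right side is a polynomial in $c$ with nonnegative coefficients. Its first two terms are $x_0+c\,(x_1-a\sigma_{k-1}(X'))$. Step 1 finishes the proof. ∎

## 5. The pointwise inequality

Let $\Sigma$ be smooth and $(k+1)$-convex. Put
$$m=n-k,\qquad d=n-\ell,\qquad \tau=\binom{n-1}k\Big/\binom{n-1}\ell,\qquad \gamma=\frac{(k-1)(k+2)}{k(k+1)} .$$
In Sections 5–7 we assume one of the following:

* **(I)** $\ell=0$;
* **(II)** $\ell=k-1\ge1$, and either $k=2$ or $\binom{n-1}{k-1}\gamma^{m}\le1$.

Define
$$\Phi=\sigma_k-\tau\sigma_\ell,\qquad\Psi=\sigma_m-\tau\sigma_d,\qquad c_0=\Psi(I_n)=\binom nk\Big(1-\frac md\Big).$$

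For a nonnegative $(n-1)\times(n-1)$ matrix $Z$, let $q(Z)=(H_k(Z)/H_\ell(Z))^{1/(k-\ell)}$, with $q=0$ where $H_k=0$. For $Z>0$, $\Phi(Z)$ has the sign of $q(Z)-1$. Let $\lambda_k(Z)=\max\{x:Z-xI\in\overline\Gamma_k\}$; this is the smallest root of $\sigma_k(Z-xI)$. Set
$$f=q\ \text{ in case (I)},\qquad f=\min\{q,\lambda_k/\gamma\}\ \text{ in case (II)}.$$
By the standard properties of Hessian quotients and the convexity of $\Gamma_k$, $f$ is continuous, concave, nondecreasing and 1-homogeneous. Also $f(I)=1$.

For a positive $n\times n$ matrix $r$ with eigenvalues $r_1\le\dots\le r_n$, put
$$f^*(r)=1/f(1/r_2,\dots,1/r_n).$$
Then $f^*$ is nondecreasing and 1-homogeneous, and $f^*(r)\le\operatorname{tr}r$. Extend it to $r\ge0$ by $f^*(r)=\inf_{\varepsilon>0}f^*(r+\varepsilon I)$. The extension is upper semicontinuous by definition. It is also lower semicontinuous, since the ordered eigenvalues of nearby nonnegative matrices dominate $1-\varepsilon$ times those of $r$.

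**Lemma 5.** *If $r>0$ and $q(1/r_1,\dots,1/r_{n-1})\ge1$, then $\Psi(r)\ge c_0\min\{1,f^*(r)\}^m$.*

*Proof.* Put $t=\max\{1,1/f^*(r)\}$. The function $\Psi$ is symmetric and affine in each $r_i$, and
$$\partial_i\Psi=\Phi\big((1/r_j)_{j\ne i}\big)\prod_{j\ne i}r_j.$$
Thus $\partial_n\Psi(r)\ge0$.

If $\partial_1\Psi(r)\ge0$, set $\hat r=(r_2,\dots,r_n)$. Otherwise decrease $r_n$ until $\partial_1\Psi=0$. By symmetry this happens by the time $r_n$ reaches $r_1$, and $\Psi$ does not increase on the way. Let $\hat r$ then be the resulting last $n-1$ entries. In both cases $\kappa=1/\hat r$ satisfies
$$\Psi(r)\ge\Psi(0,\hat r),\qquad q(\kappa)\ge1,\qquad f(\kappa)\le t .$$

The sequence $h_j=H_j(\hat r)$, with $h_n=0$, is log-concave. Hence
$$h_d/h_m\le h_{d-1}/h_{m-1}=q(\kappa)^{m-d}\le1 .$$
It follows that $\Psi(0,\hat r)\ge\Psi(0,1,\dots,1)\,h_m=c_0h_m$. If $q(\kappa)\le t$, log-concavity also gives $h_m\ge(h_m/h_{m-1})^m\ge t^{-m}$, and we are done.

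Otherwise we are in case (II), and $a:=\lambda_k(\kappa)\le\gamma t$.

Suppose first that $k\ge3$. The number $a$ is a root of $G^{(m-1)}$, where $G(x)=\prod(1-\hat r_ix)$. Lemma 3, applied to $G^{(j-1)}$, gives
$$a\ge\frac{m-j+1}{j}\,\frac{\sigma_{j-1}(\hat r)}{\sigma_j(\hat r)}\qquad(1\le j\le m).$$
Multiplying these, we get $\sigma_m(\hat r)\ge a^{-m}$. So $h_m\ge(\gamma t)^{-m}/\binom{n-1}{k-1}\ge t^{-m}$.

Now suppose that $k=2$. Then $\gamma=2/3$, $c_0=1+m/2$, and
$$\Psi(0,\hat r)=\big(\sigma_1(\kappa)-m/2\big)\Big/\prod\kappa_i.$$
Since $H_2(\kappa)\ge H_1(\kappa)\ge1$, we have $\kappa-\frac12I\in\Gamma_2$, so $a\ge\frac12$. The numbers $x_i=\kappa_i/a-1>-1$ satisfy $\sum x_i=|x|=:S$. The function $(x-\log(1+x))/x^2=\int_0^1\frac{s\,ds}{1+sx}$ is decreasing, and $x_i\le S$. Hence $\sum\log(1+x_i)\le\log(1+S)$, that is,
$$\prod\kappa_i\le a^m(\sigma_1(\kappa)-ma).$$
Therefore $\Psi(0,\hat r)\ge a^{-m}\ge(3/2)^mt^{-m}\ge c_0t^{-m}$. ∎

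### The integrands

Let $u$ be smooth on $\Sigma$, with gradient $p$, Hessian $M$, and $s=|p|<1$. Write $p=se$ with $|e|=1$, and put
$$y=\sqrt{1-s^2},\qquad\xi=p+y\nu,\qquad B=M+yA,\qquad w=w(v)=\sqrt{v^2+s^2}.$$
Let $\pi$ denote orthogonal projection onto $\xi^\perp$. We have $\partial_{e_i}\xi\cdot e_j=B_{ij}$, and $\det(\nu,\pi V_1,\dots,\pi V_n)=y\det(\xi,V_1,\dots,V_n)$ for all vectors $V_i$. Therefore
$$\sum_j t^j\,\xi^*\Theta_j=y^{-1}\det(I-p\otimes p+tB)\,dA.$$
Apply (2.1) with $\phi=\arcsin s$, and substitute $v=s\cot\alpha$, so that $S_\alpha=(M'+vA')/w$. This gives
$$\int_\Sigma\sigma_j(A)\,dA=\int_\Sigma Q_j\,dA, \tag{5.1}$$
where
$$Q_j=\frac{\sigma_j(B)-s^2\sigma_j(B')}{y}+(j+1)s^2\int_y^\infty\frac{\sigma_j(M'+vA')}{w^{j+3}}\,dv .$$
The expression $s^2\sigma_j(Z')$ is a quadratic form in $p$. Hence $Q_j$ is a linear combination of minors of $M$, with coefficients continuous in $(x,p)$ for $|p|<1$.

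If $B>0$, then $\xi$ has Jacobian $J=\det B/y>0$, and we define $r:\xi^\perp\to\xi^\perp$ by $\pi\,dx=r\,d\xi$. Equivalently, $r^{-1}(\pi\,\cdot,\pi\,\cdot)=B$. So $r>0$, the restriction of $r^{-1}$ to $e^\perp\cap T\Sigma$ is $B'$, and
$$\frac{\sigma_j(B)-s^2\sigma_j(B')}{y}=J\sigma_{n-j}(r). \tag{5.2}$$

All these quantities depend only on the jet $(x,p,M)$. For $\mu>0$, call the jet *$\mu$-admissible* if
$$M=P-zA\qquad\text{with}\quad|z|\le y,\quad P\ge0,\quad f(P')\ge\mu .$$
When $p=0$, any unit tangent vector may be chosen as $e$. Admissibility is preserved when a nonnegative form is added to $M$.

**Proposition 6.** *At a $\mu$-admissible jet, $\mathcal R_\mu:=Q_k-\tau\mu^{k-\ell}Q_\ell\ge0$. If also $B>0$, then*
$$\mathcal R_\mu\ge c_0J\min\{1/\mu,f^*(r)\}^m .$$

*Proof.* By scaling assume $\mu=1$. Put $c=y-z\ge0$, so that $B=P+cA$. Note that $A'\in\overline\Gamma_k$. Write
$$\sigma_k(P'+tA')=\sum a_it^i,\qquad\sigma_\ell(P'+tA')=\sum b_it^i,\qquad x_i=a_i-\tau b_i .$$
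Then $a_i,b_i\ge0$, and $x_0\ge0$ because $q(P')\ge1$. In case (I), $b_i=0$ for $i\ge1$. In case (II), $P'=\gamma I+E$ with $E\in\overline\Gamma_k$, and
$$H_j(P'+tA')=\sum_h\binom jh\gamma^{j-h}H_h(E+tA').$$
Compare $j=k$ with $j=k-1$. Only terms with $h\ge i$ contribute to the coefficient of $t^i$, so
$$\tau b_i\le\frac{k-i}{k\gamma}\,a_i. \tag{5.3}$$
Since $\frac{k-1}{k\gamma}=\frac{k+1}{k+2}<1$, all $x_i$ are nonnegative in both cases.

Let $g_i(v)=(v-z)^i/v$. Integrate by parts in $Q_j$, using $\frac d{dv}w^{-j-1}=-(j+1)vw^{-j-3}$ and $w(y)=1$. We obtain
$$\mathcal R_1=\frac{\Phi(B)}y+s^2\sum_{i=0}^kI_i,\qquad I_i=\int_y^\infty\big(a_iw^{-k-1}-\tau b_iw^{-\ell-1}\big)g_i'(v)\,dv. \tag{5.4}$$
The bracket is at most $x_i$, since $w\ge1$. Also $g_0'=-v^{-2}$ and $g_1'=zv^{-2}$. Therefore
$$I_0\ge-\frac{x_0}y,\qquad\text{and}\qquad I_1\ge-\frac{|z|x_1}y\ge-\frac{cx_1}{2y}\quad\text{if }z\le0 .$$

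*Claim: $I_1\ge0$ if $z>0$, and $I_i\ge0$ for $i\ge2$.* In these cases $g_i'\ge0$, because
$$g_i'=v^{-2}(v-z)^{i-2}\big[(i-2)v(v-z)+v^2-z^2\big]\qquad(i\ge2).$$
So only case (II) with $i\le k-1$ needs proof. By (5.3), it suffices to show that the mean of $1/w$ for the measure $w^{-k}g_i'\,dv$ is at least $\frac{k-i}{k\gamma}$. We use $w\in(1,\infty)$ as the variable. By Chebyshev's integral inequality, multiplying a measure by a nonnegative nonincreasing function of $w$ does not decrease this mean.

For $i=1$ the measure is $z(w/v)^3\,w^{-k-2}dw$, and $w/v$ is nonincreasing. So the mean is at least $\frac{k+1}{k+2}=\frac{k-1}{k\gamma}$.

For $i\ge2$ the measure is $(w-1)^{i-1}w^{-k-1}dw$ multiplied by
$$\Big(\frac{v-z}{w-1}\Big)^{i-2}\left[(i-2)\frac{v-z}{w-1}\,\frac{w^2}{v^2}+\frac{v^2-z^2}{w^2-1}\,\frac{w+1}w\,\frac{w^3}{v^3}\right].$$
Every displayed fraction is nonnegative and nonincreasing, because $v=\sqrt{w^2-s^2}$ is concave and $v(1)=y\ge|z|$. By the beta integral, the mean is at least $\frac{k+1-i}{k+1}$. This suffices, since
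$$\frac{k-i}{k+1-i}\le\frac{k-2}{k-1}\le\frac{(k-1)(k+2)}{(k+1)^2}=\frac{k\gamma}{k+1}.$$
The claim is proved.

From (5.4) we now have
$$y\,\mathcal R_1\ge\Phi(B)-s^2\big(x_0+\tfrac c2x_1\big). \tag{5.5}$$
Lemma 4 gives $\Phi(B)\ge x_0+\frac c2x_1\ge0$. In case (I), use it with $b=0$ and subtract $\tau$. In case (II), use $b=\tau$; its hypothesis follows from $x_0\ge0$ and Newton's inequalities. Hence $\mathcal R_1\ge0$.

We also have $\Phi(B')=\sum x_ic^i\ge x_0+\frac c2x_1\ge0$. If $B>0$, then (5.5) and (5.2) give $\mathcal R_1\ge J\Psi(r)$. Moreover $q(B')\ge1$, and $B'$ is a restriction of $r^{-1}$. By interlacing, Lemma 5 applies. ∎

## 6. An extremal convex function

Assume $0\in\Omega$, let $D_0=\operatorname{diam}\Omega$, and fix $\beta>0$. For a nonnegative $(n+1)\times(n+1)$ matrix $Z$ put
$$\mathfrak f(Z)=\min_{\dim E=n-1}f(Z|_E).$$
This is $f$ evaluated at the $n-1$ smallest eigenvalues of $Z$. It is continuous, concave, nondecreasing and 1-homogeneous.

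Let $\mathcal S$ be the set of convex 1-Lipschitz functions $V$ on $\mathbb R^{n+1}$ such that
$$\mathfrak f\big(D^2V+\beta\,\nabla V\otimes\nabla V\big)\ge e^{V/\beta} \tag{6.1}$$
almost everywhere in some neighbourhood of $\overline\Omega$. Here $D^2V$ is the Alexandrov Hessian. Define
$$U=\sup_{V\in\mathcal S}V,\qquad\lambda=\min_{\overline\Omega}e^{U/\beta}.$$

**Lemma 7.** *$U$ is finite, and it is the locally uniform limit of smooth functions $U_j\in\mathcal S$.*

*Proof.* If $a\notin\overline\Omega$ and $C$ is large, then $|x-a|-C\in\mathcal S$. For any $V\in\mathcal S$ and a fixed ball $B_0\subset\Omega$,
$$\int_{B_0}e^{V/\beta}\le\int_{B_0}(\Delta V+\beta)\le|\partial B_0|+\beta|B_0| .$$
Together with the Lipschitz bound, this shows that $U$ is finite.

The set $\mathcal S$ is closed under finite maxima, since almost everywhere the 2-jet of a maximum is the 2-jet of one of the functions. Hence $U$ is a locally uniform limit of members of $\mathcal S$.

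For $G=e^{\beta V}$, (6.1) reads $\mathfrak f(D^2G)\ge\beta G^{1+1/\beta^2}$. Mollification of $G$ preserves this on a smaller neighbourhood, by Jensen's inequality and because the singular part of $D^2G$ is nonnegative. It also preserves log-convexity and the bound $|\nabla G|\le\beta G$. So each member of $\mathcal S$ is a uniform limit of smooth members. ∎

For $\xi\in\mathbb S^n$ let
$$h(\xi)=\max_{x\in\overline\Omega}\big(x\cdot\xi-U(x)\big),$$
and let $Z(\xi)$ be the set of maximizers. The function $h$ is semiconvex on $\mathbb S^n$. By Alexandrov's theorem, almost every $\xi$ is *regular*: $h$ has a second-order expansion at $\xi$, and $\nabla h$ is differentiable at $\xi$ relative to its domain.

Let $\xi$ be regular and $x\in Z(\xi)$. The function $\xi'\mapsto h(\xi')-x\cdot\xi'$ has a minimum at $\xi$. So
$$\nabla h(\xi)=x-(x\cdot\xi)\xi,\qquad\nabla^2h(\xi)+(x\cdot\xi)I\ge0. \tag{6.2}$$
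Thus $Z(\xi)$ lies on a line parallel to $\xi$. Let $\mathbf x(\xi)$ be its point with largest $x\cdot\xi$; this is a Borel function of $\xi$. Put
$$r(\xi)=\nabla^2h(\xi)+(\mathbf x(\xi)\cdot\xi)I\ge0 .$$

Since $U$ is 1-Lipschitz, any point $\mathbf x(\xi)+t\xi\in\overline\Omega$ with $t>0$ would belong to $Z(\xi)$. So there is no such point. Consequently $\mathbf x(\xi)\in\Sigma$, and at that point
$$\xi\cdot\nu\ge0,\qquad\text{and}\qquad A(\xi,\xi)\ge0\ \text{ if }\ \xi\cdot\nu=0. \tag{6.3}$$
The distribution $\Delta h$ has total mass zero and nonnegative singular part. Hence
$$\int_{\mathbb S^n}\operatorname{tr}r\,d\xi\le nD_0|\mathbb S^n|. \tag{6.4}$$

**Lemma 8.** *For every regular $\xi_0$, we have $f^*\big(r(\xi_0)+I/\beta\big)\ge e^{-D_0/\beta}/\lambda$.*

*Proof.* Put $x_0=\mathbf x(\xi_0)$ and $\tilde r=r(\xi_0)+I/\beta$. If the assertion fails, then $1/f^*(\tilde r)>\max_{\overline\Omega}e^{U/\beta}$. With $\pi$ the projection onto $\xi_0^\perp$, set
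$$\tilde h(\xi)=x_0\cdot\xi-U(x_0)+\tfrac12\tilde r(\pi\xi,\pi\xi).$$
On a small closed cap around $\xi_0$ we have $\tilde h\ge h$, with equality only at $\xi_0$. Let $V(x)$ be the maximum of $x\cdot\xi-\tilde h(\xi)$ over this cap. Then $V$ is convex and 1-Lipschitz. On $\overline\Omega$ we have $V\le U$, with equality exactly on $Z(\xi_0)$.

Let $x=x_0-t\xi_0\in Z(\xi_0)$. Then $t\ge0$, and $\tilde r-tI\ge I/\beta$ by (6.2). The maximum defining $V(x)$ is attained only at $\xi_0$ and is nondegenerate. So $V$ is smooth near $x$, and at $x$
$$D^2V+\beta\,\nabla V\otimes\nabla V=(\tilde r-tI)^{-1}\oplus\beta\ \ge\ \tilde r^{-1}\oplus\beta .$$
Since $\tilde r^{-1}\le\beta I$, we have $\mathfrak f(\tilde r^{-1}\oplus\beta)=1/f^*(\tilde r)$. Hence there is an open neighbourhood $\mathcal N$ of $Z(\xi_0)$ on which $V+\varepsilon$ satisfies (6.1) for all small $\varepsilon>0$.

For small $\varepsilon$ and large $j$, we have $V+\varepsilon<U_j$ near the compact set $\overline\Omega\setminus\mathcal N$. So $\max\{U_j,V+\varepsilon\}\in\mathcal S$. This function exceeds $U$ at $x_0$, a contradiction. ∎

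## 7. Integrating the pointwise inequality

**Proposition 9.**
$$\int_\Sigma\big(\sigma_k(A)-\tau\lambda^{k-\ell}\sigma_\ell(A)\big)\,dA\ \ge\ c_0\int_{\mathbb S^n}\min\{1/\lambda,f^*(r(\xi))\}^m\,d\xi .$$

*Proof.* The function $U$ may have corners, and $\xi$ may be tangent to $\Sigma$ at $\mathbf x(\xi)$. We handle both by using Minty's parametrization of the graph of the subdifferential; see [AA].

Fix $0<\vartheta<1$ and put $\mu=\vartheta^2\lambda$. On $\Sigma$ write $\vartheta\nabla U_j=p+z\nu$. The Hessian of $\vartheta U_j|_\Sigma$ is $\vartheta D^2U_j|_{T\Sigma}-zA$, and $e^\perp\cap T\Sigma$ is orthogonal to $\nabla U_j$. So by (6.1), all jets of $\vartheta U_j|_\Sigma$ are $\mu$-admissible for large $j$.

*Step 1: parametrization.* Take a finite partition of unity subordinate to oriented charts $X:\overline D\to\Sigma$, where $D\subset\mathbb R^n$ is an open ball. Let $\chi\in C_c(D)$ be one of its members. Put $u_j=U_j\circ X$ and $u=U\circ X$. Choose $C$ so that the coordinate Hessians satisfy $D^2u_j+CI\ge I$ for all $j$. Define
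$$\varphi_j(\zeta)=\max_{x\in\overline D}\big(\zeta\cdot x-u_j(x)-\tfrac C2|x|^2\big),$$
and define $\varphi$ in the same way from $u$.

The maximizers $x_j(\zeta)=\nabla\varphi_j(\zeta)$ are 1-Lipschitz and converge locally uniformly to $x(\zeta)=\nabla\varphi(\zeta)$. The open sets $\{x_j\in D\}$ are uniformly bounded. On such a set, $x_j$ is a diffeomorphism onto $D$, the matrix $W_j=D^2\varphi_j$ is positive, and
$$du_j(x_j)=\zeta-Cx_j,\qquad D^2u_j(x_j)=W_j^{-1}-CI .$$
Since $\mathcal R_\mu$ is a linear combination of minors of the Hessian,
$$\mathcal R_\mu[\vartheta u_j]\,dA=\Lambda_\vartheta(\zeta,x_j,W_j)\,d\zeta,$$
where $\Lambda_\vartheta$ is a linear combination of minors of its last argument, with continuous coefficients.

Minors of the gradients of uniformly Lipschitz, uniformly convergent maps converge weakly. Put $\mathcal O=\{\zeta:x(\zeta)\in D\}$ and $W=D^2\varphi$. Letting $j\to\infty$ in (5.1) gives
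$$\int_\Sigma\big(\sigma_k(A)-\tau\mu^{k-\ell}\sigma_\ell(A)\big)dA=\sum_\chi\int_{\mathcal O}\chi(x)\,\Lambda_\vartheta(\zeta,x,W)\,d\zeta. \tag{7.1}$$

*Step 2: $\Lambda_\vartheta\ge0$ almost everywhere.* Let $x(\cdot)$ be differentiable at $\zeta\in\mathcal O$. Touch $\varphi$ strictly from below at $\zeta$ by quadratics with Hessian $W-\varepsilon I$. This produces, along a subsequence, points $\zeta_j\to\zeta$ with $W_j(\zeta_j)\to W_\infty\ge W$.

Write $W=W_\infty^{1/2}KW_\infty^{1/2}$ with $0\le K\le I$. Choose $0<K_j\le I$ with $K_j\to K$, and set $\widetilde W_j=W_j^{1/2}K_jW_j^{1/2}$ at $\zeta_j$. Then $0<\widetilde W_j\le W_j$ and $\widetilde W_j\to W$.

Replacing $W_j$ by $\widetilde W_j$ increases the Hessian, so the resulting jets remain $\mu$-admissible. We call them the *approximating jets*. Proposition 6 applied to them gives $\Lambda_\vartheta(\zeta,x,W)\ge0$.

*Step 3: change of variables.* For $\zeta\in\mathcal O$, let $p(\zeta)$ be the tangent vector at $X(x(\zeta))$ dual to the covector $\zeta-Cx(\zeta)$. The map $p:\mathcal O\to\mathbb R^{n+1}$ is Lipschitz, and $|p|\le1$. For $\vartheta\le1$ put
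$$\xi_\vartheta=\vartheta p+\sqrt{1-\vartheta^2|p|^2}\,\nu .$$
At a differentiability point of $x(\cdot)$, let $T$ be the differential of $X\circ x$. For $\vartheta<1$ let $L_\vartheta=d\xi_\vartheta$.

As $\vartheta\to1$, $L_\vartheta$ converges to a map $L:\mathbb R^n\to\xi_1^\perp$. Indeed, if $|p|<1$ then $L=d\xi_1$. If $|p|=1$, then $d|p|^2=0$ and $L=dp$; on this set $\xi_1=p$. So the area formula applies to $\xi_1$ on each of the two sets $\{|p|<1\}$ and $\{|p|=1\}$, with Jacobian $|\det L|$.

Let $\mathcal E$ be the set of $\zeta\in\mathcal O$ for which $\xi=\xi_1(\zeta)$ is regular and $X(x(\zeta))=\mathbf x(\xi)$. Then $\xi_1$ maps $\mathcal E$ bijectively onto the set of regular $\xi$ with $\mathbf x(\xi)\in X(D)$.

To see this, let $\mathbf x(\xi)=X(x)$. Then $u-\xi\cdot X$ has a minimum at $x$, so $\zeta=\xi\cdot dX(x)+Cx$ is a subgradient of $u+\frac C2|\cdot|^2$ at $x$. Thus $x(\zeta)=x$, and $\xi_1(\zeta)=\xi$ by (6.3). Injectivity holds because $x$ and $p$ determine $\zeta$.

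Differentiate the first identity of (6.2) at density points of $\mathcal E\cap\{|p|<1\}$ and of $\mathcal E\cap\{|p|=1\}$. This gives
$$\pi T=r(\xi)L\qquad\text{a.e. on }\mathcal E. \tag{7.2}$$
By (7.1), Step 2, Fatou's lemma and the area formula, it remains to prove that
$$\liminf_{\vartheta\to1}\Lambda_\vartheta(\zeta,x,W)\ge c_0|\det L|\min\{1/\lambda,f^*(r(\xi))\}^m \tag{7.3}$$
at points of $\mathcal E$ where (7.2) holds and $L$ is invertible.

*Step 4: proof of (7.3).* Fix such a point. In coordinates, the form $B$ of the $j$-th approximating jet is $B^{(j)}=\vartheta\widetilde W_j^{-1}+E_j$, where the forms $E_j$ converge to a form $E$. On the range of $W$ define
$$B_\vartheta(W\eta)=\vartheta W(\eta,\eta)+E(W\eta,W\eta)=L_\vartheta\eta\cdot T\eta .$$
Identify the range of $W$ with that of $T$. Then
$$B_\vartheta=\vartheta B_1+\varepsilon_\vartheta A,\qquad\varepsilon_\vartheta=\sqrt{1-\vartheta^2|p|^2}-\vartheta\sqrt{1-|p|^2},$$
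where $B_1(T\eta)=L\eta\cdot T\eta$. Here $\varepsilon_\vartheta>0$, and $\varepsilon_\vartheta\to0$ as $\vartheta\to1$.

By (7.2), $B_1(T\eta)=r(L\eta,L\eta)\ge0$. It vanishes only if $T\eta$ is parallel to $\xi$. So $B_1$ is positive definite if $\xi$ is not tangent to $\Sigma$.

Suppose $\xi$ is tangent. By (7.2), the range of $r$ is orthogonal to $\nu$, so $r\nu=0$. For $\eta=L^{-1}\nu$ it follows that $T\eta=a\xi$ for some $a$. Differentiating $p\cdot\nu=0$ in the direction $\eta$ gives $1+aA(\xi,\xi)=0$. With (6.3), this shows that $A(\xi,\xi)>0$.

In either case, $A$ is positive on the kernel of $B_1$. Hence $B_\vartheta$ is positive definite on the range of $W$ for $\vartheta$ close to $1$.

Fix such a $\vartheta$. For all $v$ and $\eta$,
$$\widetilde W_j^{-1}(v,v)\ge2v\cdot\eta-\widetilde W_j(\eta,\eta).$$
Let $v_j\to v\ne0$. If $v$ lies in the range of $W$, this gives $\liminf B^{(j)}(v_j,v_j)\ge B_\vartheta(v)>0$. Otherwise it gives $B^{(j)}(v_j,v_j)\to+\infty$. By compactness, $B^{(j)}>0$ for large $j$.

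The second part of Proposition 6 now applies to the approximating jets. Their Jacobians with respect to $\zeta$ converge to $|\det L_\vartheta|$. Their matrices $r$ converge to $\pi_\vartheta TL_\vartheta^{-1}$, where $\pi_\vartheta$ projects onto $\xi_\vartheta^\perp$. Therefore
$$\Lambda_\vartheta(\zeta,x,W)\ge c_0|\det L_\vartheta|\min\{1/\mu,f^*(\pi_\vartheta TL_\vartheta^{-1})\}^m .$$
Let $\vartheta\to1$. By (7.2) and the continuity of $f^*$, we obtain (7.3). ∎

## 8. Proof of Theorem 1

**The inequality under (I) or (II).** Write $R_\beta=1/\lambda$ and let $\beta\to\infty$. By Lemma 8, (6.4) and $f^*\le\operatorname{tr}$, the numbers $R_\beta$ are bounded above. Since $\Sigma$ has a point with $A>0$, we have $\int\sigma_\ell>0$. So Proposition 9 bounds $R_\beta$ away from zero. Pass to a sequence with $R_\beta\to R\in(0,\infty)$.

Fix $K>0$. By (6.4), the set $\{\operatorname{tr}r\le K\}$ has measure at least $(1-nD_0/K)|\mathbb S^n|$. On this set, Lemma 8 and the uniform continuity of $f^*$ on bounded sets give $f^*(r)\ge R-o(1)$ uniformly. Let $\beta\to\infty$ and then $K\to\infty$ in Proposition 9. We obtain
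$$\int_\Sigma\sigma_k\,dA-\tau R^{\ell-k}\int_\Sigma\sigma_\ell\,dA\ge c_0|\mathbb S^n|R^m .$$
Since $\tau\binom n\ell=\frac md\binom nk$, this is exactly $\delta_\ell(R)\le\delta_k(R)$. By (∗), (AF$_{\ell,k}$) follows. This proves the inequality in cases (a) and (b).

**Case (c).** It suffices to prove (AF$_{j-1,j}$) for $3\le j\le k$, so we check condition (II) with $j$ in place of $k$. Write $n=2tj^3\log j$ with $t\ge1$. Since $2e\log j\le j(j-1)$ for $j\ge3$,
$$\log\binom{n-1}{j-1}\le(j-1)\log\frac{en}{j-1}\le(j-1)\log(tj^4)\le4t(j-1)\log j\le\frac{2(n-j)}{j(j+1)} .$$
For this index, $\gamma=1-\frac2{j(j+1)}$. So the last expression is at most $-(n-j)\log\gamma$, as required.

**Equality.** We follow the variational argument of [GL]. Scale so that $\mathcal M_\ell=\mathcal M_k=1$. Let $\Sigma_+$ be the nonempty open set where $A\in\Gamma_{k+1}$. Small normal variations with speed $\varphi\in C_c^\infty(\Sigma_+)$ preserve the hypotheses, and
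$$\frac d{dt}\int H_j\,dA=(n-j)\int\varphi H_{j+1}\,dA.$$
Since $\Sigma$ is extremal, $H_{k+1}=H_{\ell+1}$ on $\Sigma_+$. Maclaurin's inequality then gives $H_{k+1}\ge1$ there. So $\Sigma_+$ is also closed, and $\Sigma_+=\Sigma$.

By Newton's inequalities, $H_{k+1}/H_k\le H_{\ell+1}/H_\ell$. Thus $H_\ell\le H_k$, with equality only at umbilic points. Since $\mathcal M_\ell=\mathcal M_k$, every point is umbilic, and $\Sigma$ is a round sphere. ∎
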